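# Finite spectra with a finite group action: finiteness, nilpotence and thick tensor ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite group $G$ we classify the thick tensor ideals of $\mathrm{Fun}(BG,\mathrm{Sp}^\omega)$, the category of representations of $G$ over the sphere spectrum. We also prove a nilpotence theorem for this category, and extend the finiteness assertion of the Segal conjecture to arbitrary homotopy actions on finite spectra.

## 1. Introduction

### Previous results

Thick tensor ideals of $\mathrm{Fun}(BG,\mathrm{Perf}\,k)$ were classified by Benson–Carlson–Rickard [BCR] for a field $k$, and by Lau [La] for rings including $\mathbb Z$. Borel-equivariant Lubin–Tate theory is treated in [BCHNP].

Over the sphere, the known classification concerns the compact *genuine* $G$-spectra $\mathrm{Sp}_G^\omega$. Balmer–Sanders [BS] showed that its primes are
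$$P_G(H,p,n)=\{Z: K(n)_*\Phi^HZ=0\},\qquad 0\le n\le\infty .$$
The topology was found for abelian groups in [B+], and recently for all finite groups by Burklund–Hausmann–Levy–Meier [BHLM].

A homotopy action on a finite spectrum need not come from a compact genuine one, so it has no given geometric fixed points. The natural substitute is the proper Tate construction
$$\varphi_GX=\operatorname{colim}_k\,(S^{k\rho}\otimes X)^{hG},$$
where $\rho$ is the complex reduced regular representation. For a $p$-group $G\neq 1$, this is a finite $p$-complete spectrum if $X$ comes from $\mathrm{Sp}_G^\omega$, by the Segal conjecture [Li, Gu, AGM, Ca]. Recent extensions treat tensor powers [Ni] and trivial actions [Su].

To my knowledge, both finiteness for general actions and the classification of thick tensor ideals were open for every nontrivial group. Krause [Kr, §4] points out the difficulty of the associated stable module category.

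### New results

**Theorem A.** Let $G$ be a finite $p$-group and $X$ a perfect $\mathbb S_p$-module with $G$-action. Then $\varphi_GX$ is a perfect $\mathbb S_p$-module.

By isotropy separation, it follows that $X^{hG}$ is bounded below and of finite type over $\mathbb Z_p$.

**Theorem B.** For every finite group $G$, the functor $\mathrm{Sp}_G^\omega\to\mathrm{Fun}(BG,\mathrm{Sp}^\omega)$ induces a homeomorphism
$$\operatorname{Spc}\mathrm{Fun}(BG,\mathrm{Sp}^\omega)\;\cong\;\{P_G(H,p,n): H\text{ is a $p$-group}\}\subset\operatorname{Spc}\mathrm{Sp}_G^\omega .$$
The prime over $P_G(H,p,n)$ is $\{X:K(n)_*\varphi_H(X\otimes X^\vee)=0\}$. Every object generates the same thick tensor ideal as the underlying object of some compact genuine $G$-spectrum.

Combining this with [BHLM, Theorem 1.3] makes the answer explicit. The functions $t(H)=\operatorname{type}\varphi_H(X\otimes X^\vee)$ on conjugacy classes of $p$-subgroups are exactly those with $t(K)\le t(H)+1$ whenever $K\lhd H$ and $H/K$ is cyclic.

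We also determine the stable module category of $C_p$ over $\mathbb S_p$ (Proposition 5.1) and prove a nilpotence theorem (Theorem 7.1).

### Method

Kondyrev–Mazel-Gee–Shah [KMS] show that an object of a stratified category is dualizable exactly when its strata are dualizable and each link satisfies a projection formula. We apply their test to the Borel completion of $X$, although that genuine spectrum need not be dualizable.

Theorem A says that the first half of the test always holds. Corollary 5.2 says that, for links of index $p$, the second half always holds up to a natural direct summand. This is enough to produce prime ideals. Theorem 6.2 then shows that chains of such links detect nilpotence.

Other ideas used are Carlsson's induction, Frobenius descent for differential operators (Katz, Gieseker), and the growth argument of Bernstein, as adapted to characteristic $p$ by Bavula and Lyubeznik. Proposition 2.1 is a geometric form of the relation between Dickson–Mùi invariants and the Singer construction [AGM].

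### Conventions

In §§2–6 all groups are $p$-groups, and spectra are modules over the $p$-complete sphere $\mathbb S=\mathbb S_p$. Put $\mathbb S_m=\tau_{\le m}\mathbb S$ and $\mathbb F=H\mathbb F_p$. Homology is taken mod $p$.

*Finite* means perfect, or equivalently bounded below and $p$-complete with finite-dimensional total homology. Write $\mathcal D_G$ for the category of finite spectra with $G$-action.

Every chief series of $G$ has factors of order $p$. Given one, let $\Psi_G$ be the corresponding iterate of the Tate constructions $(-)^{tC_p}$. If the series passes through $H$, then $\Psi_G=\Psi_{G/H}\Psi_H$. The functor $\Psi_G$ inverts the Euler map $X\to S^\rho\otimes X$. So it kills objects induced from proper subgroups, and there are lax monoidal transformations $(-)^{hG}\to\varphi_G\to\Psi_G$.

On bounded-below spectra, $(-)^{tC_p}$ has $p$-complete values [NS, Lemma I.2.9]. It commutes with limits of uniformly bounded-below towers, because $BC_p$ has finite type.

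Let $L$ be a lax monoidal functor. A map $f:1\to Y$ *vanishes in $L$* if its class in $\pi_0L(Y)$ is zero. It is *nilpotent in $L$* if some $f^{\otimes k}$ vanishes in $L$.

## 2. Steenrod operations as differential operators

Let $V$ be elementary abelian of rank $r\ge1$, and let $A$ be the Steenrod algebra. Put
$$R^+=H^*BV=\mathbb F_p[x_1,\dots,x_r]\otimes\Lambda(a_1,\dots,a_r),\qquad R=R^+[e^{-1}],$$
where $e$ is the Euler class of $\rho$. For $p=2$, omit all exterior variables. The product of the nonzero linear forms $x_v=\sum v_ix_i$ divides $e$.

Put $z_i=x_i/x_1$ for $i\geq2$. Let $O$ be the degree-zero part of $\mathbb F_p[x][e^{-1}]$. It is a localization of $\mathbb F_p[z]$.

Let $B=R\rtimes A$. Its modules are the $R$-modules with an $A$-action satisfying the Cartan formula. Let $D$ be the ring of differential operators on $R$. It has an $R$-basis $\partial^{[\kappa]}$, defined by $f(u+\varepsilon)=\sum\varepsilon^\kappa\partial^{[\kappa]}f(u)$, where $u=(x_i,a_i)$. All modules are graded, and limits are taken degreewise.

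**Proposition 2.1.** There is an isomorphism of graded rings $B\cong A\otimes D$, equal to the identity on $R$, with the following properties.

1. For a finite-dimensional $A$-module $N$, the module $B\otimes_AN$ is naturally isomorphic to the external product $N\boxtimes R$. For $N=\mathbb F_p$ this is the identity of $R$.
2. The element $\partial^{[\kappa]}$ lies in $e^{-3|\kappa|}R^+\cdot A\subset B$.

*Proof.* We use points with values in supercommutative $\mathbb F_p$-algebras. Let $\mathbb A=\operatorname{Spec}H^*BC_p$, an additive group with coordinates $(x,a)$. By Milnor, $\operatorname{Spec}A_*$ is the group of formal series
$$(x,a)\mapsto\Big(x+\sum_{i\ge1}\xi_ix^{p^i},\ a+\sum_{i\ge0}\tau_ix^{p^i}\Big).$$
Call these *Milnor series*. Let $\mathbb G$ be the subgroup where the $\xi_i,\tau_i$ are nilpotent and almost all zero. Its algebra of distributions is $A$.

The group $\mathbb G$ acts on $U=\operatorname{Spec}R\subset\mathbb A^r$, and $B$ is the algebra of distributions of the action groupoid. Likewise $D$ is the algebra of distributions of the groupoid $\mathbb I$ of pairs of points of $U$ that agree modulo nilpotents. We identify the action groupoid with $\mathbb G\times\mathbb I$.

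For $u\in U$, define $P_u(x,a)=(w_u(x),\,a-s_u(x))$. Here
$$w_u(x)=x\prod_{v\ne0}(1-x/x_v)=x+\sum_{i=1}^r c_i(u)x^{p^i},$$
and $s_u$ is the additive polynomial of degree less than $p^r$ with $s_u(x_i)=a_i$. The Moore determinant divides $e$, so all coefficients of $P_u$ lie in $e^{-1}R^+$. Thus $P_u$ is a Milnor series. It is also a finite étale homomorphism $\mathbb A\to\mathbb A$ whose kernel is generated by the points $(x_i,a_i)$.

Given $g\in\mathbb G$, put $u'=gu$. The map $P_{u'}g$ kills $\ker P_u$, so
$$P_{u'}\,g=g'P_u \tag{2.1}$$
for a unique polynomial map $g'$. It is a Milnor series congruent to the identity modulo nilpotents, so $g'\in\mathbb G$.

Conversely, let $g'\in\mathbb G$ and $(u,u')\in\mathbb I$. Since $P_{u'}$ is étale, (2.1) has a unique polynomial solution $g$ congruent to the identity. Uniqueness of étale lifts gives $g(0)=0$ and $gu=u'$. As a formal series $g=P_{u'}^{-1}g'P_u$, so $g\in\mathbb G$.

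Hence $(g,u)\mapsto(g',u,u')$ is an isomorphism of groupoids. It respects the scaling action that defines the grading. Passing to distributions gives $B\cong A\otimes D$.

All Milnor series act on a finite-dimensional $N$. An arrow acts on $B\otimes_AN$ through $g$, and on $N\boxtimes R$ through $g'$. By (2.1), the action of $P_u$ intertwines the two. This proves (1).

The series $\sum\varepsilon^\kappa\partial^{[\kappa]}$ corresponds to $g'=1$ and $u'=u+\varepsilon$. Put $\varepsilon=e^3\eta$, and let $J\subset R^+[[\eta]]$ be the ideal generated by the coordinates of $\eta$. The coefficients of $P_{u'}$ lie in $e^{-1}R^+[[\eta]]$, and those of $P_{u'}-P_u$ lie in $eJ$. With $g=(x+h(x),a+\theta(x))$, equation (2.1) reads
$$h=w_u-w_{u'}-\sum_i c_i(u')h^{p^i},\qquad\theta=s_{u'}(h)+s_{u'}-s_u .$$
Solving by iteration, the coefficients of $h$ lie in $eJ$ and those of $\theta$ lie in $J$. So every monomial in the coefficients of $g$ lies in $R^+[[\varepsilon/e^3]]$. This proves (2). ∎

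For a power $q$ of $p$, put $R_q=\mathbb F_p[x_1^q,\dots,x_r^q][e^{-q}]$ and $D_q=\operatorname{End}_{R_q}R$. Then $D=\bigcup D_q$. For a $D$-module $W$, put
$$W^{(q)}=\operatorname{Hom}_{D_q}(R,W)\subset W,\qquad W^D=\bigcap_q W^{(q)}.$$
Morita theory gives $W=R\otimes_{R_q}W^{(q)}$. For every power $n$ of $p$ it also gives
$$W^{(q)}=\bigoplus_{0\le k,\nu_i<n}x_1^{qk}z^{q\nu}\,W^{(qn)} .\tag{2.2}$$
Since $R$ is the colimit of the projective modules $D\otimes_{D_q}R$,
$$\operatorname{RHom}_D(R,W)=\operatorname{Rlim}_qW^{(q)} .\tag{2.3}$$
Call a $B$-module $W$ *good* if $\operatorname{Ext}^1_D(R,W)=0$ and $W^D$ is nonzero in only finitely many degrees.

Define Euler operators $E_k\in D$ by $f((1+\eta)x,a)=\sum\eta^kE_kf$. They span a copy of the ring of locally constant functions $\mathbb Z_p\to\mathbb F_p$, with $E_k$ corresponding to $\alpha\mapsto\binom\alpha k$. They commute with $O$ and preserve each $W^{(q)}$.

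Call a $B$-module $M$ *weighted* if each graded piece is Noetherian over some ring of operators commuting with the $E_k$. A Noetherian module admits no infinite family of nonzero orthogonal idempotent endomorphisms. So each graded piece of $M$ is a finite sum of weight spaces $M[\alpha]$, with $\alpha\in\mathbb Z_p$.

The unit $x_1$ raises the weight by one, so each weight occurs in only finitely many degrees. The weights of $M^{(q)}$ lie in $q\mathbb Z_p$.

**Lemma 2.2.** Let $M$ be weighted, and let
$$W=\lim_n M[t_2,\dots,t_r]/(t_i^n-z_i^{qn}),$$
where $n$ runs through the powers of $p$. Let $B$ act continuously and linearly in the $t_i$. Then $W$ is good, and $t_i\mapsto z_i^q$ induces an isomorphism $W^D\cong M^{(q)}[0]$.

For $r=1$ we have $W=M$.

*Proof.* We have $W^{(qn)}=\lim_{n'\ge n}M^{(qn)}[t]/(t_i^{n'}-z_i^{qn'})$, with surjective transition maps. So (2.3) can be computed on the cofinal diagonal $n'=n$.

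Evaluation identifies the $n$th diagonal term with $\bigoplus_\nu z^{q\nu}M^{(qn)}$. By (2.2), this is the part of $M^{(q)}$ with weights in $qn\mathbb Z_p$. In each degree the tower is therefore eventually constant, with value $M^{(q)}[0]$. ∎

## 3. Recognizing homology

Let $h$ be an exact functor from bounded-below spectra of finite type to $p$-complete spectra. Call it *convergent* if $h(Z)\simeq\lim_jh(\tau_{\le j}Z)$. For an $A$-module $W$, let $W^{\rm tors}$ consist of the elements killed by some $A^{>j}$.

**Lemma 3.1.**

1. For good $B$-modules there is a natural isomorphism $W^{\rm tors}\cong W^D$. It is the identity on $A$-invariant elements. The two subspaces have the same $R$-span.
2. Let $h$ be convergent, and suppose the $A$-action on $W=\pi_*h(\mathbb F)$ extends to a good $B$-module structure. Then $h(\mathbb S)$ is bounded below, and the assembly map identifies $H_*h(\mathbb S)$ with $W^{\rm tors}$.

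*Proof.* For finite-dimensional $N$, Proposition 2.1 and (2.3) give
$$\operatorname{Ext}_A(N,W)=\operatorname{Ext}_B(B\otimes_AN,W)\cong\operatorname{Ext}_A(N,W^D).\tag{3.1}$$
On the right, $A$ acts through the first factor of $A\otimes D$. Take $N_j=A/A^{>j}$ and pass to the colimit of $\operatorname{Ext}^0$. This gives the isomorphism in (1). Both $R$-spans equal the sum of the images of all $B$-maps $B\otimes_AN_j\to W$.

For (2), let $Z$ be finite, with Adams tower $(Z_s)$. The tower $(Z_s/p)$ is uniformly bounded below and has pro-zero homotopy groups. Convergence and $p$-completeness give $\lim h(Z_s)=0$. Convergence also shows that $h$ sends finite-type wedges of shifts of $\mathbb F$ to products. So there is a conditionally convergent spectral sequence
$$\operatorname{Ext}_A(H^*Z,W)\Rightarrow\pi_*(Z\otimes h(\mathbb S)).$$

Suppose $W^D$ lies in homological degrees at least $b$. For $Z=\mathbb S$, the $E_2$-term vanishes in stems below $b$, by (3.1). So $h(\mathbb S)$ is bounded below.

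Now let $Z$ be the minimal $j$-skeleton of $\mathbb F$, so that $H^*Z=N_j$. By (3.1), the $E_2$-term is concentrated on the zero line in stems below $b+j$. The edge map is therefore an isomorphism in a range that tends to infinity with $j$. Take the colimit over $j$. ∎

## 4. Finiteness

For $G\neq1$ put
$$T_GZ=\lim_k\,(S^{-k\rho}\otimes Z)_{hG},\qquad\hat\varphi_GY=\lim_m\varphi_G(Y\otimes\mathbb S_m).$$
The functor $T_G$ inverts Euler maps, so the cap product extends to a pairing $\varphi_GY\otimes T_GZ\to T_G(Y\otimes Z)$. Homotopy orbits preserve connectivity, so $T_GZ=\lim_mT_G(Z\otimes\mathbb S_m)$ for bounded-below $Z$. For finite $Y$ and $Z$, the pairing therefore extends to
$$\hat\varphi_GY\otimes T_GZ\to T_G(Y\otimes Z).\tag{4.1}$$

For a normal subgroup $H\lhd G$, these constructions for $H$ are $G/H$-equivariant. To see this, use the representation $\mathbb C[G]-\mathbb C[G/H]$, which restricts to a multiple of the reduced regular representation of $H$.

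**Proposition 4.1.** For $X\in\mathcal D_G$, the spectrum $T_GX$ is finite. It is zero unless $G$ is elementary abelian.

*Proof.* The functor $h=T_G(X\otimes-)$ is convergent. The module $W=\pi_*h(\mathbb F)$ is the graded dual of
$$M=\operatorname{colim}_kH^*((S^{-k\rho}\otimes X)_{hG})=H^*(X_{hG})[e^{-1}].$$
If $G$ is not elementary abelian, $e$ vanishes on every elementary abelian subgroup, so it is nilpotent by Quillen [Q]. Then $W=0$, and $T_GX=0$ by Lemma 3.1.

Let $G=V$ be elementary abelian. Then $W$ is a $B$-module, dual to the right $B$-module $M$. Each $W^{(q)}$ is degreewise profinite, so $\operatorname{Ext}^1_D(R,W)=0$. By Lemma 3.1, it remains to show that $W^D$ is finite-dimensional.

Let $M_k\subset M$ be the image of the $k$th term of the colimit. It is stable under $R^+$ and $A$. Moreover $M_k=e^{-k}M_0$, and $M_0$ is finitely generated over $R^+$. Proposition 2.1(2) gives $M_k\partial^{[\kappa]}\subset M_{k+3|\kappa|}$.

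Take linearly independent homogeneous $\phi_1,\dots,\phi_n\in W^D$. Choose homogeneous $m_l\in M_{k_0}$, of degrees at most $d_0$, with $\phi_i(m_l)=\delta_{il}$. Each $\phi_i$ kills $M\partial^{[\kappa]}$ for $\kappa\ne0$. For multi-indices in the $x$-variables, the Leibniz rule then gives
$$\phi_i(m\,\partial^{[\kappa]}x^\lambda)=\binom\lambda\kappa\phi_i(m\,x^{\lambda-\kappa}).$$
This vanishes unless $\kappa\le\lambda$, and equals $\phi_i(m)$ for $\kappa=\lambda$. Hence the elements $m_l\partial^{[\kappa]}$ are linearly independent.

Those with $|\kappa|\le N$ lie in $M_{k_0+3N}$ and have degree at most $d_0$. So for large $N$,
$$n\binom{N+r}r\le C\,\big(d_0+|e|(k_0+3N)\big)^r,$$
where $C$ depends only on $M_0$. Letting $N\to\infty$ gives $n\le C\,r!\,(3|e|)^r$. ∎

The next lemma is Carlsson's induction.

**Lemma 4.2.** Let $1\neq H\lhd G$. Then $\varphi_HX$ has a natural finite $G/H$-equivariant filtration. Each layer is either induced from a proper subgroup of $G/H$, or is $\Sigma T_{H/K}(\varphi_KX)$ with $K\subsetneq H$ normal in $G$.

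*Proof.* Put $\rho'=\mathbb C[G]-\mathbb C[G/H]$. For a genuine $G$-spectrum $E$, put $\Gamma(E)=\lim_k(S^{-k\rho'}\otimes E)^H$. Take $E=F(EG_+,X)$. Then $\Gamma(E)=0$, since the underlying Euler map is null.

Filter $E$ by isotropy, adding one $G$-conjugacy class of proper subgroups of $H$ at a time. The top quotient contributes $\varphi_HX$ to $\Gamma$. The class of $K$ contributes the sum, over its $H$-conjugacy classes, of the spectra
$$\lim_k\,(S^{-k(\rho')^K}\otimes\varphi_KX)_{hW_HK}.$$
If $K$ is not normal in $H$, then $\rho'$ has an $N_HK$-fixed vector and this limit is zero. Otherwise it is $T_{H/K}\varphi_KX$, and the sum is induced from $N_GK/H$. ∎

*Proof of Theorem A.* Induct on $|G|$, noting that $\varphi_1$ is the identity. Apply Lemma 4.2 with $H=G$, and then Proposition 4.1 to each layer. ∎

## 5. The projection formula

The $\mathbb E_\infty$-group $\mathcal P_m=\operatorname{Map}(BG,BSL_1\mathbb S_m)$ has finitely many nonzero homotopy groups, all finite $p$-groups. A complex virtual representation $\gamma$ of dimension zero gives compatible points $S^\gamma\in\mathcal P_m$.

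There are therefore invertible objects $S^{\beta\gamma}\in\mathcal D_G$ for all $\beta\in\mathbb Z_p$, multiplicative in $\beta$. For each $m$, the object $S^{\beta\gamma}\otimes\mathbb S_m$ depends only on $\beta$ modulo a power of $p$.

Let $C=C_p$, let $L$ be a nontrivial character, and put $S_\beta=S^{\beta(L-\mathbb C)}$. Let $\mathrm{stmod}(C)$ be the Verdier quotient of $\mathcal D_C$ by the thick subcategory generated by $\mathbb S[C]$. Its mapping spectra are $(X^\vee\otimes Y)^{tC}$ [Kr, Lemma 4.2].

**Proposition 5.1.** For $X\in\mathcal D_C$ put $X_\beta=(X\otimes S_\beta)^{tC}$. These finite spectra vanish for all but finitely many classes in $\mathbb Z_p/\mathbb Z$, and the evaluation map
$$\bigoplus_{\beta\in\mathbb Z_p/\mathbb Z}X_\beta\otimes S_{-\beta}\to X$$
is an equivalence in $\mathrm{stmod}(C)$. Moreover $S_\beta^{tC}=0$ for $\beta\notin\mathbb Z$. Thus
$$\mathrm{stmod}(C)\simeq\bigoplus_{\mathbb Z_p/\mathbb Z}\mathrm{Perf}(\mathbb S).$$

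*Proof.* The $B$-module $M=M(X)=\pi_*(X\otimes\mathbb F)^{tC}$ is finite-dimensional in each degree, hence weighted.

Let $c=1$ for odd $p$ and $c=2$ for $p=2$, so that $c_1(L)=x^c$. The Thom isomorphism identifies $M(X\otimes S_\beta)$ with $M$. For integral $\beta$, it preserves $M^{(1)}$ and shifts weights by $-c\beta$. The same holds for all $\beta$, since the action of each element of $B$ is locally constant in $\beta$.

Lemmas 2.2 and 3.1 now give $H_*X_\beta\cong M^{(1)}[c\beta]$. This proves the vanishing statements. It also gives $\mathbb S^{tC}=\mathbb S$.

Multiplication by $c$ is bijective on $\mathbb Z_p/\mathbb Z$, so
$$M=\bigoplus_{\beta\in\mathbb Z_p/\mathbb Z}R\otimes M^{(1)}[c\beta].$$
By the statement on $R$-spans in Lemma 3.1, the evaluation map is surjective on $M(-)$. Counting dimensions, it is bijective.

Its cofibre $X'$ thus has $M(X')=0$. The object $X'^\vee\otimes\mathbb F$ is finitely built from $\mathbb F$, so $M(X'\otimes X'^\vee)=0$. By Lemma 3.1, the endomorphism spectrum of $X'$ is zero. ∎

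By [KMS, Theorem A], a genuine lift of $X$ is dualizable exactly when its geometric fixed points are finite and the projection formula holds at $1$ and at $X^\vee$. Since $(X\otimes X^\vee)^{tC}=\bigoplus X_\beta\otimes X_\beta^\vee$, such a lift exists exactly when $X_\beta=0$ for all $\beta\notin\mathbb Z$. In particular, $S_\beta$ has no such lift for $\beta\notin\mathbb Z$. The following part of the projection formula always survives.

**Corollary 5.2.** Let $H$ be a term of a chief series of $G$. Let $X\in\mathcal D_G$, and let $Y$ be any spectrum with $G$-action. Then
$$\Psi_HX\otimes\Psi_HY\to\Psi_H(X\otimes Y)$$
has a $G/H$-equivariant retraction, natural in $Y$.

*Proof.* First let $H=C$ have order $p$. By Proposition 5.1, $\mathrm{stmod}(C)$ is the product of $\mathrm{thick}(1)$ and its orthogonal. The action of $G/C$ preserves both factors. So $X$ splits equivariantly as $X'\oplus X''$, with $X'\in\mathrm{thick}(1)$ and $X''^{tC}=0$. The map in question is the inclusion of the summand $(X'\otimes Y)^{tC}$.

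Since $X^{tC}$ is again finite, we can iterate. ∎

## 6. Iterated Tate constructions detect nilpotence

We use the following observation. If $f$ vanishes in every term of a tower of lax monoidal functors, then $f^{\otimes2}$ vanishes in the limit. Indeed, the class of $f$ lies in $\lim^1\pi_1$, and multiplication by $f$ is zero on each $\pi_1$.

**Proposition 6.1.** Let $1\ne V\lhd G$ be elementary abelian, put $Q=G/V$, and fix a chief series through $V$.

1. If $V$ is not central, then $\Psi_Q\hat\varphi_V(\mathbb S)=0$.
2. If $V$ is central, then a map $f:1\to Y$ in $\mathcal D_G$ is nilpotent in $\Psi_Q\Psi_V$ if and only if it is nilpotent in $\Psi_Q\hat\varphi_V$.

*Proof of (1).* Some $g\in Q$ acts nontrivially and unipotently on the characters of $V$. Choose characters with $g\chi=\chi\chi'$ and $g\chi'=\chi'\ne1$.

Let $\Lambda=\varphi_V\mathbb S_m$, an $\mathbb E_\infty$-ring with $Q$-action. For a large power $n$ of $p$, the bundles $\chi^{\oplus n}$ and $\chi'^{\oplus n}$ are $\mathbb S_m$-orientable. Let $\lambda\in\pi_0\Lambda$ be the ratio of their Euler classes.

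The element $g\lambda-\lambda$ maps to $1\in R$. It is therefore a unit, because $p$ is nilpotent in $\Lambda$ and $\Lambda/p$ is finitely built from the $\Lambda$-module $\varphi_V\mathbb F$.

The multiplicative norm $\pi_0\Lambda\to\pi_0\Lambda^{hQ}$ is constant on $Q$-orbits, and is additive modulo transfers from proper subgroups. So the norm of $g\lambda-\lambda$ is a unit lying in the ideal of proper transfers. Hence the Euler map $1\to S^{\rho}$ of $Q$ vanishes in $(-\otimes\Lambda)^{hQ}$.

This holds for all $m$, so its square vanishes in $(-\otimes\hat\varphi_V\mathbb S)^{hQ}$. Since $\Psi_Q$ inverts the Euler map, (1) follows. ∎

*Proof of (2).* We write $\hat\varphi_V$ as a limit of functors whose homology is coherent over Frobenius twists of $O$. We then show that $\Psi_V$ detects vanishing at the generic point, and that a class descending along every Frobenius power cannot be supported on a proper closed subset.

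**Step 1: the construction.** Choose the $x_i$ dual to a basis of $V$ adapted to the chief series. Computing one Tate construction at a time gives
$$\pi_*\Psi_V\mathbb F=\widehat O\otimes_OR,\qquad\widehat O=\mathbb F_p((z_2))\cdots((z_r)).$$
The field $\widehat O$ satisfies $\widehat O=O\otimes_{O^q}\widehat O^q$ for all powers $q$ of $p$.

Let $L_i$ be the complex character corresponding to $x_i$. Put $\gamma_i=\operatorname{Ind}_V^G(L_i-L_1)$ for $i\geq 2$. As $V$ is central, the Euler class of $\gamma_i|_V$ is $z_i^c$, where now $c=|Q|$ for odd $p$ and $c=2|Q|$ for $p=2$.

The $\gamma_i$ define compatible pointed maps $B\mathbb Z^{r-1}\to B\mathcal P_m$. As $n$ runs through the powers of $p$, we have
$$\operatorname{colim}_nH^*B(\mathbb Z/n)^{r-1}=H^*B\mathbb Z^{r-1}.$$
The same holds for spaces of maps into $B\mathcal P_m$, which is a finite tower of principal $K(\mathbb F_p,k)$-fibrations. Our maps therefore factor through a map of towers of $\mathbb E_1$-groups $(\mathbb Z/n_m)^{r-1}\to\mathcal P_m$, with $n_m\to\infty$.

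Let $N_{j,m}$ be the Thom spectrum of the restriction to the subgroup $p^j(\mathbb Z/n_m)^{r-1}$. It is an $\mathbb E_1$-$\mathbb S_m$-algebra with $G$-action. As a module it is the sum of the $S^{\nu\cdot\gamma}\otimes\mathbb S_m$ over $\nu$ in that subgroup. Define lax monoidal functors from $\mathcal D_G$ to spectra with $Q$-action by
$$F_jX=\lim_m\varphi_V(X\otimes N_{j,m}),\qquad\widehat FX=\lim_m\Psi_V(X\otimes N_{0,m}).$$
They come with maps $\cdots\to F_1\to F_0\to\widehat F$. For fixed $m$ and large $j$ we have $N_{j,m}=\mathbb S_m$. Hence $\lim_jF_j=\hat\varphi_V$.

**Step 2: homology.** Put $q_j=cp^j$ and $O_j=O^{q_j}$. We claim the following.

- **(i)** All values of $F_j$ and $\widehat F$ are bounded below and $p$-complete.
- **(ii)** $H_*F_j1=O_j$ and $H_*\widehat F1=\widehat O^c$, in degree zero and with trivial $Q$-action. The elements $z_i^{q_j}$ come from $\pi_0(F_j1)^{hQ}$.
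- **(iii)** $H_*F_jX$ is finitely generated over $O_j$, and
$$H_*F_0X=O_0\otimes_{O_j}H_*F_jX,\qquad H_*\widehat FX=\widehat O^c\otimes_{O_0}H_*F_0X.$$

Put $h(Z)=\lim_m\varphi_V(X\otimes\tau_{\le m}(N_{j,m}\otimes Z))$, so that $h(\mathbb S)=F_jX$. This functor is exact, because the Postnikov tower is exact up to pro-equivalence. Its values are $p$-complete, because $\varphi_V$ of a bounded spectrum is killed by a power of $p$. It is convergent by construction.

The ring $\tau_{\le m}(N_{j,m}\otimes\mathbb F)$ is the group algebra of $p^j(\mathbb Z/n_m)^{r-1}$, with trivial action. Call the generators of this group $u_i$.

The Euler maps identify $S^{p^j\gamma_i}$ with $1$ after applying $\varphi_V$. So the maps $S^{p^j\gamma_i}\to N_{j,m}$ give classes $t_i\in\pi_0(F_j1)^{hQ}$. Their images with $\mathbb F$-coefficients are $z_i^{q_j}u_i$. These images are $A$-invariant, being spherical.

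Thus $\pi_*h(\mathbb F)$ is the module $W$ of Lemma 2.2, with $q=q_j$ and $M=\pi_*\varphi_V(X\otimes\mathbb F)$. The module $M$ is weighted, since its graded pieces are finitely generated over $O$. Lemma 3.1 gives
$$H_*F_jX\cong M^{(q_j)}[0].$$

For $X=1$ this is $O_j$. It lies in a single degree, so it consists of $A$-invariants, and these act $B$-linearly on $W$. By naturality in Lemma 3.1, the identifications respect the ring and module structures. The first base change formula follows from (2.2).

For $\widehat F$, replace $M$ by $\pi_*\Psi_V(X\otimes\mathbb F)$. This equals $\widehat O^c\otimes_{O_0}M$, since $X\otimes\mathbb F$ is finitely built from $\mathbb F$. Each element of $B$ commutes with $q$th powers for large $q$, and $\widehat O^c=O_0\cdot\widehat O^q$. So every $O_0$-linear operator in $B$ is $\widehat O^c$-linear. This applies to $D_c$ and to the $E_k$. The same argument therefore gives $H_*\widehat FX=\widehat O^c\otimes_{O_0}M^{(c)}[0]$.

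Finally, the augmentation $u_i\mapsto1$ embeds the rings in (ii) equivariantly in $\pi_*\Psi_V\mathbb F$. The group $Q$ acts trivially there, because $V$ is central. This proves the claim.

**Step 3: (i)–(iii) persist through each Tate construction in $\Psi_Q$.** Suppose they hold at some stage, and let $C$ be the next group of order $p$. Let $F$ be one of the functors at that stage, and put $O'=H_*F1$. Then
$$\pi_*(F1\otimes\mathbb F)^{tC}=\widehat H^*(C;\mathbb F_p)\otimes O'.$$
For every $q$, the ring $O'$ is generated by the spherical classes in (ii) and by $q$th powers. So $A$ acts trivially on $O'$. Consequently $O'$ acts $B$-linearly on $M'=\pi_*(FX\otimes\mathbb F)^{tC}$, where $B$ now refers to the rank one group $C$.

The spectrum $FX\otimes\mathbb F$ has a finite Postnikov tower. Hence each graded piece of $M'$ is finitely generated over $O'$, and $M'$ commutes with the flat base changes in (iii). Lemmas 2.2 and 3.1 show that $(FX)^{tC}$ is bounded below, with homology $M'^{(1)}[0]$. This gives (i)–(iii) at the next stage.

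The extension $O_j\subset O_0$ is faithfully flat. So at each stage the tower $(F_jX)_j$ is uniformly bounded below, and its limit commutes with the next Tate construction.

From now on write $F_j$ and $\widehat F$ for $\Psi_QF_j$ and $\Psi_Q\widehat F$. They satisfy (i)–(iii), and
$$\Psi_Q\hat\varphi_V=\lim_jF_j .$$

**Step 4: the forward implication.** We may assume that $f$ vanishes in $\Psi_Q\Psi_V$. Then it vanishes in $\widehat F$.

Let $\Lambda\to\Lambda'$ be one of the ring maps $F_j1\to F_01$ or $F_01\to\widehat F1$. These rings are connective, and $\pi_0\Lambda/p=H_0\Lambda$. For a discrete module $N$ killed by $p$, property (ii) and flatness give
$$\Lambda'\otimes_\Lambda N=H_0\Lambda'\otimes_{H_0\Lambda}N.$$
By dévissage, $\Lambda'\otimes_\Lambda-$ is an exact functor on discrete modules killed by a power of $p$. So it commutes with homotopy groups of bounded-below modules killed by a power of $p$.

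Fix $b\ge1$. By (iii), this functor sends $F_j(Y/p^b)$ to $F_0(Y/p^b)$, and sends $F_0(Y/p^b)$ to $\widehat F(Y/p^b)$.

Let $C_j\subset\pi_0F_j(Y/p^b)$ be the cyclic submodule generated by $f$. By exactness, $C_j$ base changes to $C_0$, and $C_0$ base changes to zero. Write $C_j/p=O_j/\mathfrak a_j$. Then
$$\mathfrak a_0=\mathfrak a_jO_0\ \text{ for all }j,\qquad\mathfrak a_0\neq0.$$

Suppose $\mathfrak a_0$ lies in a maximal ideal $\mathfrak m$. Every element of $\mathfrak a_j$ is then the $p^j$th power of an element of $\mathfrak m$. So $\mathfrak a_0\subset\bigcap_j\mathfrak m^{p^j}=0$, by Krull's intersection theorem. This is a contradiction. Thus $\mathfrak a_0=O_0$, and $C_j=0$ for all $j$ by faithful flatness.

So $f$ is divisible by every power of $p$ in each $\pi_0F_jY$. Consider
$$\Psi_Q\hat\varphi_VY=\lim_jF_j(Y/p^j).$$
The class of $f$ vanishes in each term, and multiplication by $f$ is zero on the homotopy groups of each term. As before, $f^{\otimes2}$ vanishes in the limit.

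**Step 5: the converse.** Apply Corollary 5.2 to $Y$ and $N_{0,m}$, and pass to the limit, using that $\Psi_VY$ is finite. Then apply the corollary for $Q$. This shows that
$$\Psi_GY\otimes\widehat F1\to\widehat FY$$
is split injective.

By (ii), $\widehat F1$ is a $p$-completed wedge of copies of $\mathbb S$, indexed by a basis of $\widehat O^c$ containing $1$. So its unit is split, and $\pi_0\Psi_GY\to\pi_0\widehat FY$ is injective. A map that vanishes in $\Psi_Q\hat\varphi_V$ vanishes in $\widehat F$, hence in $\Psi_G$. ∎

**Theorem 6.2.** If $f:1\to Y$ in $\mathcal D_G$ is nilpotent in $\Psi_G$ for one chief series, then it is nilpotent in $\varphi_G$.

*Proof.* By the proof of the Jordan–Hölder theorem, any two chief series are connected by moves that change a single term $G_i$. In such a move, $V=G_{i+1}/G_{i-1}$ is generated by two normal subgroups of order $p$ of $G/G_{i-1}$. So $V$ is central and elementary abelian.

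Replace $f$ by a power that vanishes for the first series, and apply Proposition 6.1(2) to $1\to\Psi_{G_{i-1}}Y$. The functor $\hat\varphi_V$ does not depend on $G_i$, so $f$ is nilpotent for the second series. Thus $f$ is nilpotent for every chief series.

We now show, by induction on $H\lhd G$, that $f$ is nilpotent in $\Psi_{G/H}\varphi_H$ for every chief series of $G/H$. The case $H=1$ was just proved, and $H=G$ is the theorem.

By Lemma 4.2 and Proposition 4.1, $\Psi_{G/H}\varphi_H$ has a natural finite filtration with layers
$$\Sigma\,\Psi_{G/H}T_V\varphi_K,$$
where $K\lhd G$ and $V=H/K$ is nontrivial and elementary abelian.

By induction, a power of $f$ vanishes in $\Psi_{G/H}\Psi_V\varphi_K$ for all these $K$. The functor $\varphi_K$ has finite values by Theorem A, so Proposition 6.1 applies to $G/K$. A further power of $f$ therefore vanishes in every $\Psi_{G/H}\hat\varphi_V\varphi_K$.

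By the pairing (4.1), tensoring with this power induces zero on the homotopy groups of every layer, at every object of $\mathcal D_G$. If there are $\ell$ layers, its $\ell$th power vanishes in $\Psi_{G/H}\varphi_H$. ∎

## 7. The Balmer spectrum

Let $\mathcal T$ be one of the following rigid categories:

- $\mathrm{Fun}(BG,\mathrm{Sp}^\omega)$, for any finite group $G$;
- $\mathcal D_G$, for a $p$-group $G$;
- the thick subcategory $\mathcal C_G\subset\mathcal D_G$ generated by the orbits.

In the last two cases only the prime $p$ is considered.

Choose a representative and a chief series for each conjugacy class of $p$-subgroups. For $\omega=(H,p,n)$ with $0\le n\le\infty$, put
$$K_\omega X=K(n)_*\Psi_H(X\otimes\mathbb S_p).$$
Here homology is formed over $\mathbb S_p$, with $K(0)=H\mathbb Q_p$ and $K(\infty)=H\mathbb F_p$. A map $f:1\to Y$ has a class $f_\omega\in K_\omega Y$. Corollary 5.2 and the Künneth theorem give
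$$(f\otimes g)_\omega=0\iff f_\omega=0\text{ or }g_\omega=0.\tag{7.1}$$

**Theorem 7.1.** A map $f:1\to Y$ in $\mathcal T$ is tensor-nilpotent if and only if $f_\omega=0$ for all $\omega$.

*Proof.* Necessity follows from (7.1).

For sufficiency, recall that a map from a finite spectrum to a $p$-local spectrum is smash-nilpotent if it is zero on all $K(n)_*$, $0\le n\le\infty$ [HS, Theorem 3]. So the underlying map of $f$ is nilpotent. By Theorem 6.2, $f$ is also nilpotent in $\varphi_H$ for each nontrivial $p$-subgroup $H$. Here $p$-completion is harmless, because $\varphi_H$ kills objects on which $p$ is invertible.

If $H$ does not have prime power order, then $\varphi_H=0$. Indeed, the transfers from its Sylow subgroups generate the unit ideal of the stable cohomotopy ring of $BH$.

Thus $f$ is nilpotent in every $\varphi_H$. By induction on the group, we may replace $f$ by a power that is null on all proper subgroups and vanishes in $\varphi_G$. Then $f$ factors through $S(k\rho)_+\otimes Y$ for some $k$. The finite complex $S(k\rho)_+$ has proper isotropy, so $f^{\otimes N}\otimes S(k\rho)_+=0$ for some $N$. Hence $f^{\otimes(N+1)}=0$. ∎

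### Proof of Theorem B

**The points.** Let $\sigma(X)$ be the set of $\omega$ at which the coevaluation $\eta_X:1\to X\otimes X^\vee$ has nonzero class. Put
$$P_\omega=\{X:\omega\notin\sigma(X)\}=\{X:K_\omega(X\otimes Z)=0\text{ for all }Z\}.$$
This is a proper thick tensor ideal. It is prime by (7.1).

We claim that $\sigma(X)\subset\sigma(Y)$ implies that $X$ lies in the ideal $\langle Y\rangle$. Let $g:1\to Y'$ be the map to the cofibre of the evaluation $Y^\vee\otimes Y\to1$. Then $g\otimes\eta_Y=0$, so $g_\omega=0$ on $\sigma(Y)$. By Theorem 7.1, $g\otimes\eta_X$ is nilpotent. That is, $g^{\otimes k}\otimes X^{\otimes k}=0$ for some $k$.

So $X^{\otimes k}$ is a retract of $X^{\otimes k}\otimes\operatorname{fib}(g^{\otimes k})$, which lies in $\langle Y\rangle$. Ideals in a rigid category are radical, and the claim follows.

The claim says that the $P_\omega$ are dense in $\operatorname{Spc}\mathcal T$ for the constructible topology. For fixed $H$ and $p$, they form the image of a spectral map from $\operatorname{Spc}\mathrm{Sp}^\omega_{(p)}$, because $\Psi_H$ has finite values. In the integral case, those with $H=1$ together form the image of $\operatorname{Spc}\mathrm{Sp}^\omega$. These finitely many images are constructibly closed. So every prime is some $P_\omega$.

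For a compact genuine $G$-spectrum $Z$, the Segal conjecture for $C_p$, applied repeatedly, gives $\Psi_H(Z\otimes\mathbb S_p)=\Phi^HZ\otimes\mathbb S_p$. So $P_\omega$ maps to $P_G(H,p,n)$.

By [BS], the only coincidences among these images are those among the $P_G(1,p,0)$ for varying $p$. The corresponding $P_\omega$ coincide too. Hence
$$\operatorname{Spc}\mathcal T\to\operatorname{Spc}\mathrm{Sp}_G^\omega$$
is injective, with the stated image. Applied to $\mathcal D_H$, this also shows that $\sigma$ is independent of the chief series. In particular, $\sigma$ is compatible with restriction and conjugation.

**The topology.** First let $P$ be a $p$-group and $X\in\mathcal D_P$. We have shown that $\operatorname{Spc}\mathcal D_P\to\operatorname{Spc}\mathcal C_P$ is bijective.

A fully faithful geometric functor induces a spectral quotient map: a subset is quasi-compact open whenever its preimage is [Sa, Theorem 1.1]. Applied to the Ind-completions, this shows that our bijection is a homeomorphism. So $\sigma(X)=\sigma(Z)$ for some $Z\in\mathcal C_P$. By Carlsson's theorem [Ca], $\mathcal C_P$ is the category of compact $\mathbb S_p$-modules in genuine $P$-spectra.

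We descend a multiple of $Z$ to the $p$-local sphere. The rational object $Z[1/p]$ is a family of finite-dimensional graded representations of the Weyl groups $W$ over $\mathbb Q_p$. The simple factors of $\mathbb Q[W]$ have centres inside $p$-power cyclotomic fields, so they remain simple over $\mathbb Q_p$. Hence, for some $k\geq1$,
$$Z^{\oplus k}[1/p]\simeq Z'\otimes\mathbb Q_p$$
with $Z'$ a compact rational $P$-spectrum.

Glue $Z^{\oplus k}$ and $Z'$ in the recollement of $p$-local $P$-spectra into $p$-complete and rational objects. Both pieces are dualizable. For every $p$-complete $w$, the displayed equivalence gives the projection formula
$$Z'\otimes w[1/p]\simeq(Z^{\oplus k}\otimes_{\mathbb S_p}w)[1/p].$$
By [KMS, Theorem A], the glued object $Z_0$ is dualizable. So it is a compact $p$-local genuine $P$-spectrum with support $\sigma(X)$.

Now let $G$ be arbitrary and $X\in\mathrm{Fun}(BG,\mathrm{Sp}^\omega)$. Apply the above to $X\otimes\mathbb S_p$ and a Sylow $p$-subgroup $P$. The support of $\operatorname{Ind}_P^GZ_0$ consists exactly of the points $(H,p,n)$ of $\sigma(X)$. That set is therefore closed under $p$-local specialization.

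By [BS], every proper specialization in $\operatorname{Spc}\mathrm{Sp}_G^\omega$ goes from some $P_G(H,p,n)$ to some $P_G(K,p,m)$, with $K$ conjugate to a subgroup of $p$-power index in $H$. So each specialization within our image takes place among the $p$-subgroups for a single $p$.

It follows that $\operatorname{Spc}\mathcal T\to\operatorname{Spc}\mathrm{Sp}_G^\omega$ reflects specialization. An injective spectral map with this property is a homeomorphism onto its image.

Every quasi-compact open subset of the image is the trace of a quasi-compact open subset of $\operatorname{Spc}\mathrm{Sp}_G^\omega$. So each $X$ has the same support as a compact genuine $Z$, and generates the same ideal.

Finally, the condition $K(n)_*\varphi_H(X\otimes X^\vee)=0$ defines a thick tensor ideal, so it holds for $X$ exactly when it holds for $Z$. By Carlsson's theorem, it holds for $Z$ exactly when $K(n)_*\Phi^HZ=0$. This identifies the primes as stated. ∎
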